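\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Recognizing iterated stabilizations of open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides whether two open books are joined by a prescribed sequence of positive and negative stabilizations and destabilizations.
In particular, it is decidable whether a fibered link is a plumbing of Hopf bands.
The least number of moves in the Giroux correspondence and the stabilization height of a fiber surface are computable.
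\end{abstract}

\maketitle

\section{Introduction}

In \cite{IK}, Ito and Kawamuro follow an overtwisted disc through the stabilizations by which Honda, Kazez and Mati\'c \cite{HKM} make a monodromy right-veering.
They also extend the examples of Lekili \cite{Le} and Lisca \cite{Li}, in which an overtwisted disc cannot be exposed by destabilizing.
Behind these results is a basic question: which open books can be reached from a given one by a given sequence of stabilizations and destabilizations?

The theorems of Giroux \cite{Gi} and Giroux--Goodman \cite{GG} tell us when some sequence exists, but not how long it is or which moves it needs.
Melvin and Morton \cite{MeMo} show that a fibered knot in $S^3$ need not be a plumbing of Hopf bands.
Baader and Misev \cite{BM} show that arbitrarily many further plumbings may be needed before it becomes one.
To our knowledge, no algorithm for recognizing Hopf plumbings has been available.
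A direct search does not terminate.
Each move depends on the choice of an arc from an infinite set, and that choice affects all later moves.

We first state the main result, Theorem~\ref{thm:main}: for every finite list of types of moves, it is decidable whether moves of these types lead from one given open book to another.
There is no restriction on the pages or on the monodromies.
We reduce it to a problem about quadratic equations in which each unknown is a mapping class of a prescribed subsurface.

We then solve these equations by induction on the complexity of the subsurfaces.
Section~\ref{sec:one} shortens solutions in the arc and curve graph of one surface.
Section~\ref{sec:many} shows that unknowns on overlapping subsurfaces can be shortened without disturbing each other.

Lastly, we give the applications.
One can decide whether an open book is an iterated stabilization of another, and whether a fibered link is a Hopf plumbing.
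One can compute the stabilization height, the distance between two open books of the same contact structure, and the number of moves needed to expose an overtwisted disc by a negative Hopf band.
We do not bound the number of moves in advance, so the method does not decide tightness; see Remark~\ref{rem:limits}.

\section{Stabilizations and quadratic equations}

Surfaces are compact, connected and oriented, and all homeomorphisms and embeddings preserve orientation.
The group $\Mod(F)$ consists of the mapping classes that fix $\partial F$ pointwise, and $T_c$ is the right-handed Dehn twist along $c$.
An embedding $\iota\colon Y\to F$ induces $\iota_*\colon\Mod(Y)\to\Mod(F)$, which depends only on the isotopy class of $\iota$.
Open books $(F,\psi)$ and $(F',\psi')$ are \emph{isomorphic} if a homeomorphism $F\to F'$ conjugates $\psi$ to $\psi'$.

As input to an algorithm, surfaces are triangulated and maps are piecewise linear.
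We use the standard effective topology of surfaces freely.
The word problem in $\Mod(F)$ is solvable, and intersection numbers are computable.
Configurations of arcs and curves with a bounded number of cells fall into finitely many $\Mod(F)$-orbits, for which representatives can be listed.
See \cite{FM}.

\begin{definition}\cite{Gi,GG}
Let $a\subset F'$ be a properly embedded arc, and let $c\subset F'$ be a simple closed curve meeting $a$ transversely in one point.
Let $\iota\colon F\to\operatorname{int}F'$ be an embedding whose image is isotopic to $F'$ cut along $a$.
For $\varepsilon=\pm1$ we call $(F',T_c^{\varepsilon}\,\iota_*\psi)$ a \emph{stabilization of sign $\varepsilon$} of $(F,\psi)$.
The inverse operation is a \emph{destabilization of sign $\varepsilon$}.
Thus there are four \emph{types of moves}.
\end{definition}

\begin{theorem}\label{thm:main}
There is an algorithm which, given open books $A,B$ and a list $m_1,\dots,m_k$ of types of moves, decides whether there are open books
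\[
A=A_0,\ A_1,\ \dots,\ A_k\cong B
\]
such that $A_i$ is obtained from $A_{i-1}$ by a move of type $m_i$.
The same problem with no condition on $A_k$ is also decidable.
\end{theorem}

We deduce this from a statement about equations.

\begin{definition}
Take finitely many variables $x$, each ranging over a group $\Mod(Y_x)$, where $Y_x$ has nonempty boundary and is not a disc.
A \emph{quadratic system} is a finite set of equations $w_j=1$.
Each $w_j$ is a word in $\Mod(\Sigma_j)$, for some closed surface $\Sigma_j$ of genus at least two, and we require the following.
\begin{enumerate}
\item Each letter of $w_j$ is either a constant or of the form $\iota_*(x)^{\pm1}$. Here $\iota\colon Y_x\to\Sigma_j$ is a $\pi_1$-injective embedding, which may depend on the letter.
\item In the whole system, each variable occurs at most once with exponent $+1$ and at most once with exponent $-1$.
\end{enumerate}
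\end{definition}

\begin{theorem}\label{thm:eq}
There is an algorithm that decides whether a quadratic system has a solution.
\end{theorem}

\begin{remark}
The conjugacy problem is the simplest case.
It was solved by Hemion \cite{He}, and linear bounds on conjugators are due to Masur--Minsky \cite{MM} and Tao \cite{Tao}.
Our induction over subsurfaces is modeled on those two papers.
The folding argument in Lemma~\ref{lem:short} adapts the classical treatment of quadratic equations in free and hyperbolic groups \cite{CE,Ol,GL}.
A neighboring recognition problem, for quasipositive and strongly quasipositive links, is treated by Kegel and Ren \cite{KR}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:eq}]
Fix surfaces $F,F'$ with $\chi(F')=\chi(F)-1$.
Up to isotopy and the action of $\Mod(F')$, there are finitely many pairs $(a,c)$ as in the definition of a stabilization.
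For a given $a$, the embedding $\iota$ is determined, up to isotopy and precomposition with $\Mod(F)$, by a bijection of boundary components.
So we can list finitely many pairs $(\iota,c)$ such that $(F',\psi')$ is a stabilization of sign $\varepsilon$ of $(F,\psi)$ if and only if
\begin{equation}\label{eq:move}
\psi'=h\,T_c^{\varepsilon}\,\iota_*(g\psi g^{-1})\,h^{-1}
\end{equation}
for a pair on the list and some $g\in\Mod(F)$, $h\in\Mod(F')$.
Cap every boundary component of $F'$ with a one-holed torus.
The result $\Sigma$ has genus at least two, and $\Mod(F')\to\Mod(\Sigma)$ is injective \cite[\S3.6]{FM}.
Hence we may read \eqref{eq:move} in $\Mod(\Sigma)$.

There are finitely many possibilities for the topological types of the pages of $A_1,\dots,A_k$, and for the pair $(\iota,c)$ at each move.
For each possibility write \eqref{eq:move} for every move, with new variables $g,h$ each time.
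The monodromies $\psi_i$ of $A_i$ are variables too, except for those that are given.
Variables belonging to a disc are omitted.
Inverting equations where necessary, we arrange that $\psi_i$ has exponent $-1$ in the $i$-th equation and $+1$ in the next.
This is a quadratic system, and Theorem~\ref{thm:eq} applies.
If $k=0$, we solve one conjugacy equation for each bijection of boundary components.
\end{proof}

\section{Short solutions on a single surface}\label{sec:one}

In this section $Y$ has genus $g$, has $b\geq1$ boundary components, and has complexity $\xi(Y)=3g+b-3\geq1$.
Parametrize the boundary circles.
Let $\Gamma$ be the group of isotopy classes of homeomorphisms of $Y$ that respect the parametrizations but may permute the circles.
The permutation map $\sigma\colon\Gamma\to\mathfrak S_b$ has kernel $\Mod(Y)$.
The boundary twists form a normal subgroup $\Z^b$, and $\overline\Gamma=\Gamma/\Z^b$ is the mapping class group of the punctured surface $\operatorname{int}Y$.

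Let $\A(Y)$ be the graph whose vertices are the essential arcs and non-peripheral essential curves of $Y$, with edges for disjointness.
Endpoints of arcs may move along $\partial Y$, so $\Gamma$ acts through $\overline\Gamma$.
Fix a vertex $o$ and put
\[
|f|=d(o,fo)\qquad(f\in\Gamma).
\]
This norm is symmetric and subadditive, but its balls are infinite.
Every vertex is within a computable distance $r_1$ of $\Gamma o$.

We use the following published facts.
\begin{itemize}
\item[(A1)] $\A(Y)$ is connected and $\delta$-hyperbolic for a computable $\delta\geq1$ \cite{HPW}. We take $\delta$ large enough for the four-point condition, and write $O(\delta)$ for a quantity bounded by a universal multiple of $\delta$.
\item[(A2)] Given $r_0$, there are computable $R_0,N_0$ such that at most $N_0$ elements of $\overline\Gamma$ move both of two vertices at distance $\geq R_0$ by at most $r_0$ \cite{Bo,We}.
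\item[(A3)] There is a computable $\epsilon>0$ such that $d(p,z^mp)\geq m\epsilon$ for every pseudo-Anosov $z$, every vertex $p$ and every $m\geq1$ \cite{GT}.
\item[(A4)] Take two arcs in minimal position, each with a chosen end. A \emph{unicorn arc} of the pair is one of the two arcs, or an embedded arc formed by two initial segments that end at a common point. If $a_0,\dots,a_m$ are arcs with chosen ends and $m\leq2^k$, then every unicorn arc of $(a_0,a_m)$ is within distance $k$ of a unicorn arc of some $(a_i,a_{i+1})$ \cite[\S\S3--4]{HPW}.
\end{itemize}
Facts (A1)--(A3) are usually stated for the curve graph.
For $\xi(Y)\geq2$, its inclusion in $\A(Y)$ is an equivariant quasi-isometry with universal constants \cite[Lemma 2.2]{MM}.
For the two surfaces with $\xi(Y)=1$, they are classical facts about the Farey graph.
We need (A2) for only one value of $r_0$.

Fact (A4) has the following consequence:
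\begin{equation}\label{eq:unicorn}
\text{if $d(a,a')\leq s$, then each unicorn arc of $(a,a')$ is within $2s+2$ of $a$.}
\end{equation}
Indeed, take a path of length at most $s$ from $a$ to $a'$.
For each edge choose an essential arc that is disjoint from, or equal to, each end of that edge.
Together with $a$ and $a'$ these form a sequence in which consecutive arcs miss a common vertex of the path.
Their unicorn arcs miss that vertex as well, and (A4) applies.

The next lemma replaces the pigeonhole argument that one would use in a locally finite graph.
Its periodic case is close in spirit to results of Liang \cite{Lia} and Tang \cite{Tan}.
We give a direct proof in order to have computable constants.

\begin{lemma}\label{lem:cent}
For every $r$ there is a computable $R=R(Y,r)$ with the following property.
Suppose that $z\in\Gamma$ moves two vertices $u,v$ by at most $r$, and that $d(u,v)\geq R$.
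Then some $h\in\Mod(Y)$ commutes with $z$ and satisfies $d(u,hv)<d(u,v)$.
\end{lemma}

\begin{proof}
Fix a geodesic $[u,v]$.
By hyperbolicity, $z$ moves each of its points by at most $r+O(\delta)$.
We consider the Nielsen--Thurston type of the image $\bar z\in\overline\Gamma$.

\emph{Reducible of infinite order.}
All powers of $z$ move some curve $\gamma$ by at most $1$.
Since $z^n$ moves $u$ by at most $nr$, it moves by $O(\delta)$ each point of $[\gamma,u]$ at distance at least $nr+O(\delta)$ from $u$.
Let $r_0$ be this bound $O(\delta)$ on the displacement, and apply (A2) to $1,\bar z,\dots,\bar z^{N_0}$.
We get $d(\gamma,u)\leq R_0+N_0r+O(\delta)$, and likewise for $v$.
So this case does not occur when $R$ is large.

\emph{Pseudo-Anosov.}
Choose a multiple $m$ of $b!$ such that $m\epsilon$ is a large multiple of $\delta$.
Put $y=z^m\in\Mod(Y)$, and let $p$ be a middle vertex of $[u,v]$.
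If $R$ is large compared with $mr$, then $yp$ is within $O(\delta)$ of a vertex $p'\in[u,v]$.
By (A3), $d(p,p')\geq m\epsilon-O(\delta)$.
If $p'$ is nearer to $u$ than $p$ is, then
\[
d(u,yv)\leq d(u,p')+O(\delta)+d(p,v)<d(u,v).
\]
Otherwise the same estimate holds for $y^{-1}$, with $p$ and $p'$ exchanged.

\emph{Periodic.}
Realize $\bar z$ by an isometry of a complete hyperbolic metric of finite area on $\operatorname{int}Y$.
Its order $N$ is at most $6|\chi(Y)|$, by comparison of areas.
For a vertex $p\in[u,v]$, choose a geodesic arc $a\colon\mathbb R\to\operatorname{int}Y$ with $d(a,p)\leq1$.

Consider the $N$ rays $\bar z^ja(-\infty,t]$ as $t$ increases.
They are disjoint for $t\ll0$.
Stop at the first time two of them meet, or at $t=\infty$ if this never happens, and let $G$ be their union.
This is an invariant embedded graph with at most $2N$ edges.
It contains an essential arc $c$ which is either $a$ itself or a unicorn arc of $(a,\bar z^ja)$ for some $j$.
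Since $d(a,\bar z^ja)\leq N(r+O(\delta))+2$, statement \eqref{eq:unicorn} gives a computable bound $d(c,p)\leq\rho$.

Fill in the punctures.
The image of $G$ in the quotient orbifold, together with the cone points and the punctures, lies in a triangulation of computably bounded size.
Lifting it gives an invariant triangulation of bounded size in which $c$ is an edge path.
Consider the data formed by this triangulation, its automorphism $\bar z$, the path $c$ and the numbering of the punctures.
The number of isomorphism types of such data is at most a computable number $K$.

If $R$ is large, choose $K+1$ vertices of $[u,v]$ at mutual distances greater than $2\rho$.
Two of them have isomorphic data.
Call them $p_1,p_2$, with $p_1$ nearer to $u$, and call their arcs $c_1,c_2$.
We obtain $\bar h\in\overline\Gamma$ which fixes each puncture, commutes with $\bar z$, and takes $c_2$ to $c_1$.
Then
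\[
d(u,\bar hv)\leq d(u,p_1)+2\rho+d(p_2,v)<d(u,v).
\]

It remains to find a lift of $\bar h$ that commutes with $z$.
Any lift $h$ lies in $\Mod(Y)$ and satisfies $hzh^{-1}=tz$ with $t\in\Z^b$.
Since $z^N\in\Z^b$ commutes with $h$, we have $(tz)^N=z^N$.
Thus the coordinates of $t$ sum to zero along each cycle of $\sigma(z)$.
Hence $t=\sigma(z)s-s$ for some $s\in\Z^b$, in additive notation, and $sh$ commutes with $z$.
\end{proof}

\begin{lemma}\label{lem:short}
Consider a system of equations in $\Gamma$, each of the form
\[
x_1^{\pm1}k_1\,x_2^{\pm1}k_2\cdots x_m^{\pm1}k_m=1\qquad(m\geq1),
\]
with variables in $\Mod(Y)$ and constants $k_i\in\Gamma$.
Suppose that each variable occurs at most once with each exponent, that there are at most $n$ occurrences in all, and that all $|k_i|\leq L$.
If there is a solution, then there is one with all $|x|\leq B$, where $B$ is computable from $Y,n,L$.
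\end{lemma}

The constants $k_i$ range over an infinite set, and $B$ depends only on their norms.

\begin{proof}
Join two equations when they share a variable.
We may assume that the resulting graph is connected.

Suppose first that some variable $y$ occurs only once.
Choose a spanning tree rooted at the equation containing $y$.
Set all variables equal to $1$, except $y$ and the edges of the tree, and solve for these from the leaves to the root.
Their norms are bounded in terms of $n$ and $L$.
By induction their images under $\sigma$ are the same as in the given solution, so they lie in $\Mod(Y)$.
From now on every variable occurs twice.

\emph{Step 1: a surface.}
Take a polygon for each equation, and glue the two sides labeled by each variable.
This gives a compact connected oriented surface $Q$ with a cell decomposition $\Delta_0$.
Its boundary edges are labeled by the constants, and all its vertices are on $\partial Q$.
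The given solution is a $\Gamma$-valued cocycle on $\Delta_0$, that is, a labeling of the oriented edges whose product around each face is $1$.
Let $\tau$ be the composition of $\sigma$ with the holonomy along paths between boundary vertices.

Call $(\Delta,\lambda)$ \emph{admissible} if
\begin{itemize}
\item[(i)] $\Delta$ is a cell decomposition of $Q$ with one face, which agrees with $\Delta_0$ on $\partial Q$;
\item[(ii)] $\lambda$ is a $\Gamma$-valued cocycle on $\Delta$ with the given boundary labels;
\item[(iii)] the holonomy of $\sigma\circ\lambda$ is $\tau$.
\end{itemize}
Such a pair is obtained from the given solution by deleting edges.
Choose one that minimizes the sum of the norms of the interior edges.
We can remove interior vertices of valence one or two without increasing this sum.
An Euler characteristic count then shows that there are at most $E=3(1-\chi(Q))$ interior edges.

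\emph{Step 2: the labels of this pair are bounded.}
Put $l_0=L$ and $l_{i+1}=\Phi(l_i)$, where $\Phi$ is a computable function that grows fast enough for the estimates below.
For some $i\leq E$, no interior edge has norm in $(l_i,l_{i+1}]$.
Call an edge \emph{long} if its norm exceeds $l_{i+1}$.
We show that there is no long edge.
We use the same symbol for an edge path and its label.

Suppose otherwise, and write the boundary of the face as $e_1u_1\cdots e_mu_m$.
Here the $e_j$ are long and the $u_j$ contain no long edge, so that $|u_j|\leq D=(2E+n)l_i$.
Put $f_j=e_ju_j$.
If $|f_jf_{j+1}|>\max(|f_j|,|f_{j+1}|)+2\delta$ held for all $j$, then the four-point condition would show by induction that $|f_1\cdots f_j|$ increases strictly with $j$.
This is impossible, since $f_1\cdots f_m=1$.
Hence the boundary of the face contains a subword $eue'$, with $e,e'$ long and $|u|\leq D$, such that
\[
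|eue'|\leq\max(|e|,|e'|)+2D+2\delta.
\]
The Gromov product of $o$ and $eue'o$ at $eo$ is therefore
\[
P=\tfrac12\bigl(|e|+|ue'|-|eue'|\bigr)\geq\tfrac12\,l_{i+1}-2D-\delta.
\]
Each oriented edge occurs at most once in the boundary of the face, so $e'\neq e$.

Suppose that $e'\neq e^{-1}$.
Choose $f\in\Gamma$ such that $fo$ is within $r_1+O(\delta)$ of the center of the triangle $o,\ eo,\ eue'o$.
Subdivide $e$ into two edges labeled $f$ and $f^{-1}e$.
Join the new vertex across the face to the end of the subword $eue'$, by an edge labeled $f^{-1}eue'$.
This cuts the face in two, and the two sides of $e'$ lie in different pieces.
Deleting $e'$ gives an admissible pair.
The three new norms have sum at most
\[
|e|+|e'|+D-P+3r_1+O(\delta).
\]
For suitable $\Phi$ this is less than $|e|+|e'|$, contradicting minimality.

Suppose that $e'=e^{-1}$.
Then $P$ is the Gromov product of $e^{-1}o$ and $ue^{-1}o$ at $o$.
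So $u$ moves by at most $r=2D+O(\delta)$ each point of $[o,e^{-1}o]$ within distance $P-D$ of $o$.
For suitable $\Phi$ we have $P-D\geq R(Y,r)$.
Apply Lemma~\ref{lem:cent} to $o$ and a vertex of this geodesic at distance $R(Y,r)$ from $o$.
It gives $h\in\Mod(Y)$ that commutes with $u$ and satisfies $|he^{-1}|<|e^{-1}|$.
Replace the label $e$ by $eh^{-1}$.
The product $eue^{-1}$ is unchanged, this edge occurs nowhere else, and $\sigma(h)=1$.
We again have an admissible pair with a smaller sum, a contradiction.

Thus every label has norm at most $l_E$.

\emph{Step 3: return to the original variables.}
The group $\Mod(Q)$ is finitely generated and acts on the finite set of possible holonomies $\tau$.
So the stabilizer of $\tau$ has finite index, with computable coset representatives.
It follows that, modulo this stabilizer, the decompositions in (i) with at most $E$ interior edges form a computable finite list.
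The stabilizer preserves admissibility and norms, so we may assume that $\Delta$ is on the list.

Each edge of $\Delta_0$ is now homotopic, relative to its ends, to an edge path in $\Delta$ of computably bounded length.
The holonomies of $\lambda$ along these paths solve the original system.
They have bounded norm, and by (iii) the values of the variables lie in $\Mod(Y)$.
For a given $n$ there are only finitely many pairs $(\Delta_0,\tau)$, so the bound is computable from $Y,n,L$.
\end{proof}

\section{Short solutions on overlapping subsurfaces}\label{sec:many}

We now prove Theorem~\ref{thm:eq}.
A variable on a pair of pants can be replaced by a product of three variables on annuli, so we assume that no $Y_x$ is a pair of pants.
We give annuli complexity $0$.
A variable is \emph{top} if its surface has the largest complexity in the system, and a \emph{top letter} is an occurrence of such a variable.
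We identify homeomorphic surfaces $Y_x$ with one model.
For $x=T^n$ on an annulus we put $|x|=|n|$.

A \emph{domain} in a closed surface $\Sigma$ is an isotopy class of $\pi_1$-injective subsurfaces with nonempty boundary, other than discs and pairs of pants.
We use subsurface projection $\pi_Z$ as in \cite[\S2]{MM}.
It takes values in $\A(Z)$ or, when $Z$ is an annulus, in the arc graph of the annular cover.
A set of curves \emph{cuts} $Z$ if its projection is nonempty.
We write $d_Z(\alpha,\beta)$ for the diameter of $\pi_Z(\alpha)\cup\pi_Z(\beta)$.
We need three elementary properties.
\begin{itemize}
\item[(P1)] If finite sets of curves $\alpha,\beta$ cut $Z$, then $d_Z(\alpha,\beta)$ is bounded by a universal linear function of the largest intersection number in $\alpha\cup\beta$.
\item[(P2)] If $W\neq Z$ are domains and $\xi(W)\leq\xi(Z)$, then either $\partial W$ cuts $Z$, or $W$ and $Z$ are disjoint up to isotopy.
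\item[(P3)] If $Z$ is an annulus, algebraic intersection of arcs defines a signed twisting number. It is additive up to a universal error, its absolute value is $d_Z$ up to a universal error, and it is preserved by mapping classes that preserve $Z$. The twist $T_Z^n$ changes it by $n$ up to a universal error \cite[\S2.4]{MM}.
\end{itemize}
Two domains of the same complexity \emph{cross} if they are neither equal nor disjoint.
By (P2), the boundary of each then cuts the other.

Consider one equation $\ell_1\cdots\ell_n=1$ in $\Mod(\Sigma)$, and fix a solution of the system.
Choose a finite set of curves $\mu$ that fills $\Sigma$.
Let $p_t$ be the value of $\ell_1\cdots\ell_t$ and put $\mu_t=p_t\mu$, so that $\mu_0=\mu_n=\mu$.
The \emph{domain of the letter} $\ell_t=\iota_*(x)^{\pm1}$ is
\[
Z_t=p_{t-1}\iota(Y_x)=p_t\iota(Y_x).
\]

\begin{lemma}\label{lem:letter}
There is a constant $c$, computable from the system and independent of the solution, such that the following hold for the domain $Z$ of any top letter.
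\begin{enumerate}
\item If $\ell_t$ is a variable letter and $\partial Z_t$ cuts $Z$, then $d_Z(\partial Z_t,\mu_{t-1})\leq c$ and $d_Z(\partial Z_t,\mu_t)\leq c$.
\item We have $d_Z(\mu_{t-1},\mu_t)\leq c$, unless $\ell_t$ is a variable letter with domain $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curves $\partial Z_t$ meet $\mu_{t-1}$ and $\mu_t$ exactly as $\iota(\partial Y_x)$ meets $\mu$.
So (1) follows from (P1).
Statement (2) for a constant letter also follows from (P1).

For a variable letter with $Z_t\neq Z$, use (P2).
If $\partial Z_t$ cuts $Z$, then (2) follows from (1) after enlarging $c$.
Otherwise $\mu_t=f\mu_{t-1}$, where $f$ is supported in the domain $Z_t$, which is disjoint from $Z$.
If $Z$ is not an annulus, then $f$ acts trivially on $\A(Z)$.
If $Z$ is an annulus, then so is $Z_t$, and $f$ fixes some curve that crosses $Z$.
By (P3), $f$ then moves every arc of the annular cover a universally bounded distance.
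\end{proof}

The next lemma groups the top letters in the way that letters cancel in a graph product.

\begin{lemma}\label{lem:blocks}
There is a constant $L$, computable from the system and independent of the solution, such that the top letters of the equation can be partitioned into an ordered list of \emph{blocks} with the following properties.
\begin{enumerate}
\item The letters of a block have a common domain $Z$.
\item If their positions are $t_1<\dots<t_m$, then
\[
d_Z(\mu_{t_i},\mu_{t_{i+1}-1})\leq L\quad(1\leq i<m),\qquad d_Z(\mu_{t_1-1},\mu_{t_m})\leq L.
\]
\item If a letter of a later block lies between $t_1$ and $t_m$, then its domain is disjoint from $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We remove the blocks one at a time.
Suppose that some have been removed, that they satisfy (2) with a constant $L'\geq c$, and that they satisfy (3) with all remaining top letters counted as later.
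The \emph{span} of a block is the interval from its first letter to its last.
The \emph{displacement} in $Z$ of an interval $\ell_{s+1}\cdots\ell_t$ is $d_Z(\mu_s,\mu_t)$.

Call an interval of letters \emph{$Z$-free} if it contains no remaining letter with domain $Z$, and each of its ends is an end of the word or is next to a remaining top letter whose domain equals or crosses $Z$.
By (3), the spans of the removed blocks with domain $Z$ are nested or disjoint, and each lies either inside or outside any $Z$-free interval.
So a $Z$-free interval is a union of such spans and of single letters to which Lemma~\ref{lem:letter}(2) applies.
Its displacement in $Z$ is at most $nL'$.

A \emph{$Z$-run} is a maximal set of remaining letters with domain $Z$ such that no remaining top letter between two of them has a domain crossing $Z$.
A run satisfies (1) and (3).
The intervals between its consecutive letters are $Z$-free, so it satisfies the first bound in (2).
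It remains to find a run whose span has bounded displacement.

If every domain has at most one run, take any run, let $Z$ be its domain, and let $I$ be the whole word.
Then $I$ has displacement at most $c$ in $Z$, after enlarging $c$ to bound the diameters of the projections of $\mu$.

Otherwise, choose two consecutive runs with a common domain $W$ such that the interval $I$ between them is as short as possible.
Some remaining top letter in $I$ has a domain $Z$ that crosses $W$.
Every $Z$-run meeting $I$ is contained in $I$.
By minimality there is only one such run, and we take it.
The two letters next to $I$ have domain $W$.
So $I$ has displacement at most $2c$ in $Z$, by Lemma~\ref{lem:letter}(1).

In both cases, the parts of $I$ before and after the chosen run are $Z$-free.
The span of the run therefore has displacement at most $2c+2nL'$.
Remove this run as the next block.
After at most $n$ steps no top letter remains.
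\end{proof}

\begin{proposition}\label{prop:top}
If a quadratic system has a solution, then it has one in which $|x|\leq B$ for all top variables $x$, where $B$ is computable from the system.
\end{proposition}

\begin{proof}
Fix a solution and apply Lemma~\ref{lem:blocks} to each equation.
We change only the top variables.
Suppose first that their surfaces are not annuli.

Consider a block with positions $t_1<\dots<t_m$, domain $Z$, model surface $Y$, and letters $(\iota_i)_*(x_i)^{\varepsilon_i}$.
Put $E_i=p_{t_i-1}\circ\iota_i\colon Y\to\Sigma$, and write $\simeq$ for isotopy of embeddings.
Then $p_{t_i}\circ\iota_i\simeq E_i\circ x_i^{\varepsilon_i}$.
All these embeddings have image $Z$.
For $i<m$ we can therefore choose $k_i\in\Gamma$ with
\[
E_i\circ x_i^{\varepsilon_i}\circ k_i\simeq E_{i+1}.
\]
Define $k_m\in\Gamma$ by
\begin{equation}\label{eq:block}
x_1^{\varepsilon_1}k_1\cdots x_m^{\varepsilon_m}k_m=1.
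\end{equation}
Then $E_m\circ x_m^{\varepsilon_m}\circ k_m\simeq E_1$.
Let $c'$ bound the distance from $\iota(o)$ to the projection of $\mu$ in $\A(\iota(Y_x))$, over all top letters of the system.
By Lemma~\ref{lem:blocks}(2), all $|k_i|\leq L+2c'$.

Now hold the $k_i$ fixed, and regard \eqref{eq:block}, over all blocks of all equations, as a system for the top variables.
For each model surface it is a solvable system of the kind in Lemma~\ref{lem:short}.
So it has a solution $(x')$ of computably bounded norm.
We claim that $(x')$, together with the old values of the other variables, solves the original system.

Let $\ell'_t$ be the new value of the letter $\ell_t$, and put $D_t=p_{t-1}\ell'_t\ell_t^{-1}p_{t-1}^{-1}$.
Telescoping gives
\[
\ell'_1\cdots\ell'_n=D_1\cdots D_n\,p_n=D_1\cdots D_n.
\]
Here $D_t=1$ unless $\ell_t$ is a top letter, and in that case $D_t$ is supported in $Z_t$.
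For a block as above, put
\[
a_i=x_1^{\varepsilon_1}k_1\cdots x_{i-1}^{\varepsilon_{i-1}}k_{i-1},
\qquad
\eta_i=(x'_i)^{\varepsilon_i}x_i^{-\varepsilon_i}\in\Mod(Y).
\]
Since $E_i\simeq E_1\circ a_i$, we have $D_{t_i}=(E_1)_*(a_i\eta_ia_i^{-1})$.
Both $(x)$ and $(x')$ satisfy \eqref{eq:block}, so the same telescoping in $\Gamma$ gives $\prod_i a_i\eta_ia_i^{-1}=1$.
Hence
\begin{equation}\label{eq:cancel}
D_{t_1}\cdots D_{t_m}=1.
\end{equation}
By Lemma~\ref{lem:blocks}(3), the factors of the first block commute with all factors that lie between them in $D_1\cdots D_n$.
By \eqref{eq:cancel} they can be collected and deleted.
We repeat this for each block in order, and obtain $D_1\cdots D_n=1$.

Suppose now that the top surfaces are annuli, and write $x=T^{n_x}$.
By (P3) and Lemma~\ref{lem:blocks}(2), for each block the integer $\sum_i\varepsilon_in_{x_i}$ has computably bounded absolute value.
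Prescribing these sums gives a solvable system of integer linear equations.
It belongs to a computable finite list of such systems, so it has a computably bounded solution $(n'_x)$.
For this solution $D_{t_i}=T_Z^{\varepsilon_i(n'_{x_i}-n_{x_i})}$.
Thus \eqref{eq:cancel} holds, and we conclude as before.
\end{proof}

A bound on the norm lets us replace a top variable by variables on smaller surfaces.

\begin{lemma}\label{lem:expand}
Given $Y$ with $\xi(Y)\geq1$ and an integer $B$, one can compute a finite list of words with the following properties.
Each word consists of constants in $\Mod(Y)$ and of distinct variables supported on $\pi_1$-injective subsurfaces of $Y$ of smaller complexity.
Every $x\in\Mod(Y)$ with $|x|\leq B$ is a value of one of these words.
\end{lemma}

\begin{proof}
Choose representatives $v_1=o,v_2,\dots$ of the finitely many $\Mod(Y)$-orbits of vertices of $\A(Y)$.
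Choose a finite set $\mathcal T\subset\Mod(Y)$ such that every orbit of oriented edges has a representative $(v_i,tv_j)$ with $t\in\mathcal T$.
Following a path of length $m\leq B$ from $o$ to $xo$, we can write
\[
x=s_0t_1s_1\cdots t_ms_m,
\]
where each $t_l\in\mathcal T$ and each $s_l$ stabilizes some $v_i$.

In the stabilizer of an arc or curve $v$, the elements that preserve an orientation of $v$ form a subgroup of index at most two.
This subgroup is the product of the commuting groups supported on the components of $Y$ cut along $v$ and on annuli parallel to $\partial Y$.
These subsurfaces have smaller complexity than $Y$, once pairs of pants are replaced by annuli.
So each $s_l$ is a coset representative times one element from each of these groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
We use induction on the largest complexity of a variable.
If it is $0$, Proposition~\ref{prop:top} leaves finitely many assignments, and we test each by solving word problems.

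Otherwise compute $B$ as in Proposition~\ref{prop:top}.
For each top variable choose one of the words of Lemma~\ref{lem:expand}, written in new variables, and substitute it for every occurrence.
Each choice gives a quadratic system of smaller complexity, and there are finitely many choices.
A solution of any of these systems gives a solution of the original one.
Conversely, if the original system is solvable, then Proposition~\ref{prop:top} and Lemma~\ref{lem:expand} show that one of the new systems is solvable.
\end{proof}

\section{Hopf plumbings and overtwisted discs}

Stabilizing an open book amounts to plumbing a Hopf band onto its page.
A fibered link in $S^3$ is a \emph{Hopf plumbing} if its open book is obtained from $(D^2,\mathrm{id})$ by stabilizations of either sign.

\begin{corollary}\label{cor:plumb}
The following problems are decidable.
Each may be posed for stabilizations of either sign, or for positive stabilizations only.
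\begin{enumerate}
\item Is a given open book an iterated stabilization of another given open book?
\item Is a given fibered link in $S^3$ a Hopf plumbing?
\item Can a given open book be destabilized $k$ times in succession?
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the Euler characteristics of the pages determine the number of moves.
So there are finitely many lists of types, and Theorem~\ref{thm:main} applies to each.
Problem (2) is a special case of (1).
If the oriented link is given by a diagram, we first find its open book by enumerating all open books together with all piecewise linear homeomorphisms from their bindings and ambient manifolds to the link and $S^3$.
This search terminates because the link is fibered.
Problem (3) is covered by the last sentence of Theorem~\ref{thm:main}.
\end{proof}

By the Giroux correspondence \cite{Gi,BHH}, two open books that support contactomorphic structures have a common positive stabilization.
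By Giroux and Goodman \cite{GG}, every fiber surface in $S^3$ becomes a Hopf plumbing after finitely many stabilizations of either sign.
The least number needed is its \emph{stabilization height} \cite{BM}.

\begin{corollary}\label{cor:height}
The following numbers are computable.
\begin{enumerate}
\item The stabilization height of a fiber surface in $S^3$.
\item For two open books supporting contactomorphic structures, the least number of positive stabilizations and destabilizations that joins them. The same holds for the least total number of positive stabilizations after which they become isomorphic.
\item For an open book supporting an overtwisted structure, the least number of positive stabilizations and destabilizations after which it is a negative stabilization.
\end{enumerate}
\end{corollary}

\begin{proof}
For each $k$, the statement that the number is at most $k$ is a finite disjunction of instances of Theorem~\ref{thm:main}.
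In (1), use at most $k$ stabilizations followed by destabilizations to the disc.
In (3), end the list with a negative destabilization and leave the last open book free.
We test $k=0,1,2,\dots$ in turn.

The search terminates in (1) and (2) by the theorems just quoted.
In (3), Eliashberg's classification \cite{El} implies that the contact structure is supported by some negative stabilization; see \cite{HKM}.
The Giroux correspondence joins this open book to the given one.
\end{proof}

\begin{remark}
A negative stabilization is not right-veering.
So, after the moves found in Corollary~\ref{cor:height}(3), the construction in \cite[\S2]{IK} draws a transverse overtwisted disc with one negative elliptic point.
A sequence of destabilizations has length at most the first Betti number of the page.
Hence one can also decide whether positive destabilizations alone lead to a negative stabilization.
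\end{remark}

\begin{remark}\label{rem:limits}
Three things are not proved here.
First, we give no a priori bound on the number of moves in Corollary~\ref{cor:height}, so the search in (3) does not stop on a tight open book.
Second, we do not decide whether an open book destabilizes to an arbitrary non-right-veering one, because we have not expressed that condition by equations.
Third, our bounds are iterated once for each level of subsurface complexity, and we make no claim that the algorithm is efficient.
\end{remark}

\end{document}
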